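\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\G}{\varGamma}
\newcommand{\La}{\varLambda}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title[Simplicial volume of 4-manifolds fibered over surfaces]{Bounded cohomology and simplicial volume of 4-manifolds fibered over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
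Let $X$ be an oriented surface bundle with closed fiber of genus $g>1$ over a closed oriented surface of positive genus.
We show that the simplicial volume of $X$ satisfies
\[
\|X\|\leq C_g\,\chi(X),
\]
where $C_g$ depends only on $g$ and not on the monodromy.
Because of degenerate Kleinian surface groups, no bound in terms of fiber and base holds for surface bundles of dimension three, or of any dimension greater than four.
The inequality is a special case of an estimate for every closed oriented smooth 4-manifold in terms of a stable map to a surface.
As applications, we bound the simplicial volume of Lefschetz fibrations and simplified trisections, and show that integration along the fiber of a surface bundle preserves boundedness of cohomology classes in degree four and in no other degree greater than two.
\end{abstract}

\subjclass[2020]{57N65, 57K20, 57K40, 57R45}
\keywords{Simplicial volume, bounded cohomology, surface bundles, curve complex}

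\maketitle

Throughout this paper, $X$ stands for a closed connected oriented smooth 4-manifold, $\|X\|$ for its simplicial volume, $B$ for a closed connected oriented surface and $\Sigma_g$ for the closed oriented surface of genus $g$.

Soma \cite{so1,so2} proved that the bounded fundamental class of a hyperbolic 3-manifold homotopy equivalent to $\Sigma_g$ has the largest possible seminorm as soon as one end is degenerate.
The rigidity theorems for representations of Farre \cite{fa} and Nakano and Soma \cite{ns} are built on this fact.
Its geometric source is that two surfaces of genus $g$ in such an end can enclose arbitrarily large volume.
The same phenomenon is seen in closed manifolds.
If $\phi$ is pseudo-Anosov, then the mapping tori $M_{\phi^n}$ share their fiber and their base, while $\|M_{\phi^n}\|=n\|M_\phi\|$ tends to infinity.
Products with closed hyperbolic manifolds give similar examples in every dimension $\geq 5$.
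So, in these dimensions, Gromov's upper bound \cite{gr} for the simplicial volume of a product has no analogue for surface bundles.
This leaves dimension four.

For a $\Sigma_g$-bundle $X$ over $B$ with $g>1$, the known estimates are mostly from below.
Hoster and Kotschick \cite{hk} proved $\|X\|\geq 4\chi(X)$.
Bucher \cite{bu1,bu2} improved this to $\|X\|\geq 6\chi(X)$, with equality for products of hyperbolic surfaces, and Bucher and Campagnolo \cite{bc} found bundles for which the inequality is strict.
In the other direction, $\|X\|=0$ if $B$ is a torus by Bowden \cite{bd}, see also Bucher and Neofytidis \cite{bn}, and Bowditch \cite{bw2} showed that there are only finitely many atoroidal bundles with given fiber and base.
To our knowledge, it was not known whether $\|X\|$ is bounded on the set of all bundles with given fiber and base of genus $>1$.

Theorem \ref{thm_A} shows that it is, and it allows singular fibers.
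Every $X$ admits a stable map $f:X\longrightarrow B$, also called a Morse 2-function, see Subsection \ref{ss_stable}.
Let $s(f)$ be the total number of cusps, double points of fold images and components of the critical set of $f$.
We say that $f$ has \emph{genus at most} $g$ if the genera of the components of each regular fiber add up to at most $g$.

\begin{mtheorem}\label{thm_A}
For any $g$, there exists a constant $C_g$ such that every stable map $f:X\longrightarrow B$ of genus at most $g$ satisfies
\begin{equation}\label{eqn_A}
\|X\|\leq C_g\bigl(s(f)+|\chi(B)|\bigr).
\end{equation}
\end{mtheorem}

For stable maps from 3-manifolds to the plane, whose fibers are circles, an estimate of this form is due to Costantino and Thurston \cite{ct} and Gromov \cite{gr2}.
The new difficulty here is the monodromy of the fibers, on which \eqref{eqn_A} imposes no condition.

\begin{mcorollary}\label{cor_B}
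Suppose that $g>1$. Then the following {\rm (i)--(iii)} hold.
\begin{enumerate}[\rm (i)]
\item
If $X$ is a $\Sigma_g$-bundle over a surface of positive genus, then
\[
6\chi(X)\leq \|X\|\leq C_g\,\chi(X).
\]
\item
If $X\longrightarrow B$ is a Lefschetz fibration of genus $g$, possibly achiral, with $n$ critical points, then $\|X\|\leq C_{g+1}(4n+|\chi(B)|)$.
\item
If $X$ has a simplified trisection of genus $g$, then $\|X\|\leq (4g+3)C_g$.
\end{enumerate}
\end{mcorollary}

Every $X$ has a simplified trisection by Baykur and Saeki \cite{bs}.
Assertion (iii) should be compared with the fact that hyperbolic 3-manifolds of Heegaard genus two have unbounded volume.

The next corollary is the form which (i) takes in bounded cohomology.
A real cohomology class $\alpha$ is \emph{bounded} if the infimum $\|\alpha\|_\infty$ of the supremum norms of its singular cocycles is finite.

\begin{mcorollary}\label{cor_C}
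Let $p:E\longrightarrow Z$ be an oriented $\Sigma_g$-bundle over any CW-complex, where $g>1$.
Then integration along the fiber satisfies
\[
\|p_!\alpha\|_\infty\leq C_g\|\alpha\|_\infty
\]
for all $\alpha\in H^4(E,\mathbb{R})$.
On the other hand, for any $n\geq 3$ with $n\neq 4$, there exist such a bundle and a bounded class $\alpha\in H^n(E,\mathbb{R})$ for which $p_!\alpha$ is not bounded.
\end{mcorollary}

To prove Theorem \ref{thm_A}, we cut the fibers along curves until only finitely many local models remain.
Over a circle, this amounts to choosing a path in the pants graph, whose length controls the volume by Brock \cite{br} and Agol \cite{ag}.
Over a surface, length is replaced by area in the curve complex.
Hyperbolicity bounds this area in terms of the topology of the surface alone (Section \ref{s_fill}).
Section \ref{s_cut} iterates the bound in a chain complex modeled on the boundary strata of the Deligne--Mumford compactification, and Section \ref{s_int} converts the result into a fundamental cycle of $X$.

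Products show that $C_g$ in \eqref{eqn_A} must be at least $12(g-1)$.
Our argument gives no explicit value of $C_g$, and it does not settle the following.

\begin{question}
Can $C_g$ be chosen linear in $g$?
Does Corollary \ref{cor_B}\,(iii) hold, with some constant depending on $g$, for trisections which are not simplified?
\end{question}

\section{Preliminaries}

Here we fix notation and state the known results which will be used.
General references are Frigerio \cite{fr} for bounded cohomology, Farb and Margalit \cite{fm} for mapping class groups and Golubitsky and Guillemin \cite{gg} for stable maps.

\subsection{Stable maps to surfaces}\label{ss_stable}

A smooth map $f:X\longrightarrow B$ is \emph{stable} if each critical point is a fold or a cusp, with local model
\[
(t,\pm x^2\pm y^2\pm z^2)\quad\text{or}\quad (t,x^3+tx\pm y^2\pm z^2)
\]
respectively, and $f$ is injective on the critical set except for transverse double points of fold arcs.
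Stable maps are open and dense, and any map close to a stable map is equivalent to it.
So we may suppose that $f$ is real analytic.

The following description is read off from the local models.
Apart from isolated points, a fiber $F_b=f^{-1}(b)$ is a \emph{nodal surface}.
That is, it is obtained from a closed oriented surface $\overline F_b$, possibly empty or disconnected, by identifying finitely many disjoint pairs of points.
Choose small disjoint balls around the critical points on $F_b$.
Outside these balls, $f$ is a trivial bundle over a neighborhood of $b$.
Inside each ball, $F_b$ is a cone, onto which the nearby fibers retract.

Choose a subanalytic triangulation of $B$ in which the critical values form a subcomplex and the cusp values and double points are vertices, and let $\cT$ be its barycentric subdivision.
By Euler's formula, we can arrange that $\cT$ has at most
\begin{equation}\label{eqn_T}
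c_0\bigl(s(f)+|\chi(B)|+1\bigr)
\end{equation}
triangles, where $c_0$ is a universal constant.
We write a simplex of $\cT$ as $t=(b_0,\dots,b_n)$, where the $b_j$ are barycenters of simplices of decreasing dimension.
Then $X_t=f^{-1}(t)$ deformation retracts onto $F_{b_n}$.
Since the sets $X_t$ are subanalytic, $X$ has a triangulation in which all of them are subcomplexes \cite{hi}.

For an edge $(b,b')$ of $\cT$, transport $\overline F_b$ along the edge to a fiber close to $F_{b'}$.
We denote by $V(b,b')\subset \overline F_b$ the compact subsurface which is carried into the balls chosen for $b'$.
For a triangle $(b_0,b_1,b_2)$, one can suppose after an isotopy that $V(b_0,b_1)\subset \mathrm{Int}\,V(b_0,b_2)$.
The curves $\partial V(b_0,b_2)$ then correspond to the curves $\partial V(b_1,b_2)$.

\subsection{Bounded cohomology and amenable sets}\label{ss_amen}

For a set $\Omega$, let $C_*(\Omega)$ be the real oriented chain complex of the full simplex with vertex set $\Omega$.
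If a group $\G$ acts on $\Omega$, then the complex $C_*(\Omega)_\G$ of coinvariants has the quotient $\ell^1$-norm.
Any two equivariant maps $\Omega\longrightarrow\Omega'$ are chain homotopic by the antisymmetrized prism operator, whose norm in degree $n$ is at most $n+1$.
In particular, $C_*(\Omega)_\G$ and $C_*(\Omega')_\G$ have canonically isomorphic homology if there are equivariant maps in both directions.

Suppose that $\G=\pi_1(X)$ and $\Omega\neq\emptyset$.
Triangulate $X$ and choose an equivariant map from the vertices of the universal covering $\widetilde X$ to $\Omega$.
The fundamental cycle of $X$ then defines a class $[X]_\Omega\in H_4(C_*(\Omega)_\G)$.

\begin{lemma}\label{l_amen}
If all stabilizers of $\Omega$ are amenable, then $\|X\|\leq \|z\|$ for any cycle $z$ representing $[X]_\Omega$.
\end{lemma}

\begin{proof}
The bounded alternating invariant cochains on $\Omega$ compute $H_b^*(\G,\mathbb{R})=H_b^*(X,\mathbb{R})$ isometrically, see \cite{gr} and \cite[Theorem 4.23]{fr}.
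So $|\langle\alpha,[X]\rangle|\leq \|\alpha\|_\infty\|z\|$ for all $\alpha\in H^4_b(X,\mathbb{R})$.
By duality \cite{gr}, $\|X\|$ is the supremum of the left-hand side over all $\alpha$ with $\|\alpha\|_\infty\leq 1$.
\end{proof}

\subsection{Curve complexes}

Let $Y$ be a connected oriented surface of genus $h$ with $n$ punctures and $\chi(Y)<0$, and set $\xi(Y)=3h-3+n$.
Its mapping class group $\Mod(Y)$ is virtually torsion-free.
We fix a pointed model surface $Y_0$ in each homeomorphism class.
A \emph{marking} of $Y$ is an isotopy class of orientation-preserving homeomorphisms $Y_0\longrightarrow Y$.

A \emph{curve} is an isotopy class of essential non-peripheral simple loops, and a \emph{multicurve} is a possibly empty set of disjoint curves.
A curve is regarded as disjoint from itself.
The non-empty multicurves are the simplices of the curve complex $\cC(Y)$.
When $\xi(Y)=1$, this complex is discrete and is the vertex set of the Farey triangulation.

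An action on a graph is \emph{acylindrical} if, for any $\varepsilon>0$, there exist $R_0$ and $N$ such that any two points at distance $\geq R_0$ are simultaneously moved by at most $\varepsilon$ by at most $N$ group elements.
A complex satisfies a \emph{linear isoperimetric inequality} if there exists $K$ such that every edge loop of length $\ell$ can be contracted by crossing at most $K\ell$ 2-cells.
We denote by $d_Z$ the distance between the projections of two curves to the curve graph of a subsurface $Z$, which may be an annulus, see \cite{mm2}.
The following facts are known.

\begin{enumerate}[(C1)]
\item
If $\xi(Y)\geq 2$, then the 1-skeleton of $\cC(Y)$ is connected and hyperbolic \cite{mm1}, and $\Mod(Y)$ acts on it acylindrically \cite{bw1}.
If $\xi(Y)=1$, the same holds for the Farey graph, for example by \cite[Proposition 5.2]{os}.
\item
If $\xi(Y)\geq 3$, then $\cC(Y)$ is simply connected \cite{ha}.
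\item
Disjoint curves $a,b$ which both cut $Z$ satisfy $d_Z(a,b)\leq 3$ \cite{mm2}.
\item
If $d_Z(a,b)\leq N$ for $Z=Y$ and for all subsurfaces $Z$ cut by both $a$ and $b$, then the intersection number of $a$ and $b$ is bounded in terms of $N$ and $Y$ \cite{cr,wa}.
\end{enumerate}

\section{Equivariant fillings}\label{s_fill}

Webb \cite{we} proved a linear isoperimetric inequality for curve complexes.
We also need a version for $\xi(Y)=2$, where the complex is not simply connected.
So we include a proof, which follows his idea of applying the tightening procedure of \cite{mm2} to loops.

\begin{lemma}\label{l_loop}
Suppose that $\xi(Y)\geq 2$.
Then there exist finitely many $\Mod(Y)$-orbits of embedded edge loops such that $\cC(Y)$ with disks attached along these loops satisfies a linear isoperimetric inequality.
\end{lemma}

\begin{proof}
In a hyperbolic graph, a loop of length $\ell$ is decomposed into at most $\ell$ loops of uniformly bounded length, see \cite[III.H.2]{bh}.
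So it suffices to show by induction on $n$ that a loop of length $n$ is filled by boundedly many triangles and disks, with the disks taken from finitely many orbits.
This is clear for $n\leq 3$.

Consider more generally a cyclic sequence $v_1,\dots,v_n$ of non-empty multicurves with $v_i$ disjoint from $v_{i+1}$.
A choice of one component from each $v_i$ gives an edge loop, and two such loops differ by at most $2n$ triangles.
We say that the sequence is \emph{reduced} if the following two conditions hold.
\begin{enumerate}[(a)]
\item
If $i,j$ have cyclic distance $\geq 2$, then each component of $v_i$ crosses each component of $v_j$.
\item
If $i,j$ have cyclic distance $\geq 3$, then no curve is disjoint from both a component of $v_i$ and a component of $v_j$.
\end{enumerate}
If the sequence is not reduced, then one of its edge loops splits into two loops of length $<n$, and the induction applies.

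Suppose that it is reduced.
By (a), $v_{i-1}\cup v_{i+1}$ fills a connected subsurface $F_i$, which is disjoint from $v_i$.
If $v_i$ differs from the multicurve $\partial F_i$, then replace $v_i$ by $\partial F_i$.
This changes a chosen edge loop by at most two triangles.
We repeat the operation as long as the sequence remains reduced.
After an operation at $i$, a new value of $v_{i\pm 1}$ is disjoint from $\partial F_i$ and each of its components crosses $v_{i\mp 1}\subset F_i$, so it also lies in $F_i$.
Thus the next operation at $i$ uses a proper subsurface of $F_i$, which has smaller $\xi$.
After at most $n\xi(Y)$ operations, we reach either a non-reduced sequence or a reduced one with $v_i=\partial F_i$ for all $i$.

It remains to show that sequences of the latter kind form finitely many orbits.
Their edge loops are embedded by (a).
For a proper subsurface $Z$, let $I$ be the set of $i$ such that $v_i$ does not cut $Z$.
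By (b), any two elements of $I$ have cyclic distance at most $2$.
If $i-1,i+1\in I$, then $Z$ can be isotoped off $F_i$ and hence $i\in I$.
It follows that the complement of $I$ is a cyclic interval.
By (C3), any two curves of the sequence which cut $Z$ have $d_Z$-distance at most $3n$, and this is also true for $Z=Y$.
By (C4), all intersection numbers in the sequence are bounded, which leaves finitely many possibilities up to homeomorphism.
\end{proof}

\begin{lemma}\label{l_L}
If $\xi(Y)\geq 1$, then $\Mod(Y)$ acts cocompactly on a connected simplicial complex $L$ with the following properties.
\begin{enumerate}[\rm (i)]
\item
The 1-skeleton of $L$ is hyperbolic, the action on it is acylindrical, and $L$ satisfies a linear isoperimetric inequality.
\item
The barycentric subdivision of $\cC(Y)$ is a full invariant subcomplex of $L$.
The remaining vertices, called \emph{extra vertices}, have finite stabilizers.
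There are none if $\xi(Y)\geq 3$.
\item
If $\xi(Y)=1$, then every marking of $Y$ is an extra vertex.
Moreover $L$ can be chosen to contain any finitely many given orbits of edges which join a marking to another marking or to a curve.
\end{enumerate}
\end{lemma}

\begin{proof}
By \emph{coning off} an embedded loop $\lambda$, we mean attaching a cone with a new vertex to $h\lambda$ for every $h\in\Mod(Y)$.
The new vertices have trivial stabilizers.

If $\xi(Y)\geq 3$, let $L$ be the barycentric subdivision of $\cC(Y)$.
By (C2), the loops of Lemma \ref{l_loop} bound disks of uniformly bounded area in $\cC(Y)$.
If $\xi(Y)=2$, subdivide $\cC(Y)$ and cone off one loop from each orbit in Lemma \ref{l_loop}.

If $\xi(Y)=1$, start with the Farey triangulation, where an embedded loop of length $\ell$ bounds $\ell-2$ triangles.
Subdivide it barycentrically, and join each marking $m$ by an edge to $m(c)$, where $c$ is a fixed curve in $Y_0$.
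Next add the given orbits of edges.
Complete one edge of each new orbit to an embedded loop by a path in the previous complex, and cone off this loop.

In every case, the 1-skeleton is equivariantly quasi-isometric to the graph in (C1).
Any loop can be pushed off the added edges at linear cost, so (i) holds.
\end{proof}

The next lemma is the main estimate.
The passage from disks and annuli to arbitrary surfaces is similar to the one used by Postle and Thomas \cite{pt} in graph coloring.
Triangles in a triangulation are allowed to have identifications on their boundaries.

\begin{lemma}\label{l_fill}
Suppose that a virtually torsion-free group $H$ acts on a connected simplicial complex $L$ so that Lemma \ref{l_L}\,{\rm (i)} holds.
Then there exists $K$ with the following property.
Let $R$ be a compact connected oriented surface whose boundary is divided into $\ell\geq 0$ edges, $\mu:\pi_1(R)\longrightarrow H$ a homomorphism and $u:\partial\widetilde R\longrightarrow L$ a $\mu$-equivariant simplicial map.
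Then, for some $d$, there exist a connected $d$-fold covering $R'\longrightarrow R$ and a triangulation of $R'$ with at most
\[
Kd\,(\ell+|\chi(R)|+1)
\]
triangles, extending the given division of the boundary, such that $u$ extends to a $\pi_1(R')$-equivariant simplicial map $\widetilde R\longrightarrow L$.
\end{lemma}

\begin{proof}
If $R$ is a sphere, take a constant map.
Otherwise, by passing to a finite covering, we may assume that the image of $\mu$ is torsion-free.

A \emph{pattern} consists of a compact graph $\Theta\subset R$ and an equivariant labeling of the regions of $\widetilde R\setminus\widetilde\Theta$ by vertices of $L$.
The graph may have circle components, its interior vertices are trivalent, and it ends at the midpoints of those boundary edges which $u$ does not collapse.
The two labels along an edge must span an edge of $L$, the three labels at a trivalent vertex must span a triangle, and the labels must agree with $u$ on the boundary.
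The \emph{area} is the number of trivalent vertices of $\Theta$.
Since $L$ is simply connected, $u$ has an equivariant simplicial extension for some triangulation, and the dual of this extension is a pattern.

\medskip
\noindent\emph{Step 1.}
Let $N\subset R$ be a disk or an essential annulus whose boundary crosses $\Theta$ in $m$ points.
We show that the pattern can be changed inside $N$ so as to have area at most $K_1(m+1)$ there, where $K_1$ depends only on the action.

For a disk this is the isoperimetric inequality, and the area can be made zero if $m=0$.
For an annulus, let $\gamma\in H$ be the image of the core.
If $\gamma=1$, fill the two boundary loops by disks and join the disks by a tube.
On the tube put parallel circles labeled by an edge path in $L$.
These do not contribute to the area.

If $\gamma\neq 1$, then it has infinite order.
Take labels $x,y$ on the two boundary lines of $\widetilde N$.
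Each of them is moved at most $m$ by $\gamma$.
After replacing $y$ by some $\gamma^jy$, we have $D:=d(x,y)\leq d(x,\gamma^jy)$ for all $j\in\mathbb{Z}$.
Let $p_0,\dots,p_D$ be a geodesic from $x$ to $y$.
Choose an integer $\delta>0$ such that each vertex on a side of a geodesic quadrilateral is within $\delta$ of a vertex on another side.
Let $R_0,N_0$ be the acylindricity constants for $\varepsilon=2\delta$.
Suppose that $0\leq j\leq N_0$ and $N_0m+\delta<i<D-N_0m-\delta$.
The quadrilateral $x,y,\gamma^jy,\gamma^jx$ shows that $d(p_i,\gamma^jp_{i'})\leq\delta$ for some $i'$.
Then
\[
D\leq d(x,\gamma^jy)\leq i+\delta+D-i',\qquad D\leq d(\gamma^jx,y)\leq i'+\delta+D-i.
\]
So $|i-i'|\leq\delta$ and $d(p_i,\gamma^jp_i)\leq 2\delta$.
Since this holds for $N_0+1$ distinct elements $\gamma^j$, we obtain $D\leq R_0+2N_0m+2\delta+2$.
Cut $N$ along a simple spanning arc which lifts to an arc from the region of $x$ to that of $y$, and label the arc by $p_0,\dots,p_D$.
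The result is a disk with boundary length $m+2D$, and the claim follows.

\medskip
\noindent\emph{Step 2.}
Take a pattern of least area $a$.
We show that $a\leq K_2(\ell+|\chi(R)|+1)$.

Let $h\leq |\chi(R)|+1$ be the genus of $R$.
A graph of valence at most three with $a$ vertices on a surface of genus $h$ becomes planar after deleting $O(\sqrt{ha})$ vertices \cite{dv}.
For any $r\geq 1$, a planar graph with at most $a$ vertices breaks into components with at most $r$ vertices after deleting $O(a/\sqrt r)$ vertices \cite{lt}.
Apply these facts to the subgraph of $\Theta$ spanned by the trivalent vertices.
We get a set $J$ of vertices with
\begin{equation}\label{eqn_J}
|J|\leq c\bigl(\sqrt{ha}+a/\sqrt r\bigr),
\end{equation}
where $c$ is universal, such that each remaining component $Q$ has $|Q|\leq r$ vertices.
Take disjoint regular neighborhoods $N_Q$ of these components.
If $\partial N_Q$ crosses $\Theta$ in $m_Q$ points, then $\sum m_Q\leq 3|J|+\ell$.

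If $N_Q$ is null-homotopic in $R$, then it lies in a disk bounded by one of its boundary circles.
By Step 1 and minimality, $m_Q>0$ and $|Q|\leq 2K_1m_Q$.
To each of the other $N_Q$, add the disks bounded by its inessential boundary circles.
This gives disjoint incompressible subsurfaces $\widehat N_Q$.
At most $|\chi(R)|+1$ of them are not annuli.
If $\widehat N_Q$ is an annulus and $m_Q>0$, then again $|Q|\leq 2K_1m_Q$.
The annuli with $m_Q=0$ fall into at most $2|\chi(R)|+1$ parallel classes.
Each class lies in one annulus whose boundary misses $\Theta$, so it contains at most $K_1$ vertices altogether.
Thus
\[
a\leq (1+6K_1)|J|+2K_1\ell+(r+2K_1)(|\chi(R)|+1).
\]
Fix $r$ with $(1+6K_1)c/\sqrt r\leq 1/3$.
Since $(1+6K_1)c\sqrt{ha}\leq a/3+(1+6K_1)^2c^2h$, the claim follows from \eqref{eqn_J}.

\medskip
\noindent\emph{Step 3.}
Erase each inessential circle of $\Theta$ together with everything inside it.
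We have no bound on the number $n$ of the remaining circles.
However $\pi_1(R)$ is residually finite, and these circles have infinite order in it.
So there exists a finite regular covering $R'\longrightarrow R$, of degree $d$ say, such that each of them has order at least $n$ in the covering group.
The lifted pattern has at most $d$ circles and $d(a+\ell)$ vertices.
By Euler's formula, its graph is a subcomplex of a triangulation of $R'$ with $O(d(a+\ell+|\chi(R)|+1))$ triangles, whose vertices include the given ones on the boundary.

Subdivide barycentrically, and assign to the barycenter of each simplex the label of an adjacent region, in an equivariant way.
The three labels on a new triangle all occur around a single old vertex, so they span a simplex of $L$.
Along each of the given boundary edges, the label changes at most once.
Hence these edges can be restored by attaching fans of triangles with degenerate images.
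This gives the required triangulation and map.
\end{proof}

\section{The complex of cut surfaces}\label{s_cut}

In this section and the next, we fix a countable group $\G$.
No constant will depend on $\G$.
All surfaces are equipped with principal $\G$-coverings, which need not be connected.
A loop or a connected subsurface is \emph{$\G$-trivial} if the covering is trivial over it.

A \emph{$\G$-surface} is a connected oriented surface $Y$ of finite type with $\chi(Y)<0$ such that neither $Y$ nor any loop around a puncture is $\G$-trivial.
An \emph{isomorphism} of $\G$-surfaces is an isotopy class of orientation-preserving equivariant homeomorphisms of the coverings.
There is a natural homomorphism $\Aut(Y)\longrightarrow\Mod(Y)$.
A \emph{framing} of $Y$ consists of a homomorphism $\pi_1(Y_0)\longrightarrow\G$ and an isomorphism to $Y$ from the model surface $Y_0$ with the associated covering.
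The group $\Aut(Y)$ acts freely on the framings, and every marking underlies some framing.

Let $\sigma$ be a finite system of disjoint simple loops in $Y$, which may be inessential, peripheral or parallel.
In each component of $Y\setminus\sigma$, fill in the $\G$-trivial punctures.
Those of the resulting surfaces which are $\G$-surfaces are called the \emph{pieces} of $\sigma$.
The only piece of $\emptyset$ is $Y$.
Any piece $W$ of a non-empty multicurve satisfies $\xi(W)<\xi(Y)$.
For a system $\tau\supset\sigma$ and a piece $W$ of $\sigma$, let $\tau_W$ be the multicurve in $W$ determined by the essential non-peripheral loops of $\tau\cap W$.

\begin{lemma}\label{l_piece}
A system has the same pieces as the multicurve which it determines.
If $\sigma\subset\tau$, then the pieces of $\tau$ are the pieces of the multicurves $\tau_W$, where $W$ runs over the pieces of $\sigma$.
These identifications are canonical and are compatible with further cutting.
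\end{lemma}

\begin{proof}
A system is reduced to a multicurve by successively deleting a loop which bounds an innermost disk or once-punctured disk, or which cobounds an annulus containing no loops with another loop.
After filling, such a region is a sphere or a twice-punctured sphere, so it is not a piece.
The filled surface adjacent to it is unchanged by the deletion, up to a homeomorphism which is the identity away from that region.
This proves the first assertion.
Cutting and filling along $\tau$ can be done in two stages, and a surface which is $\G$-trivial or has $\chi\geq 0$ yields no pieces.
So the second assertion follows from the first.

An isomorphism of $\G$-surfaces is determined by its restriction to a subsurface which carries the fundamental group.
All of our identifications are the identity on such subsurfaces, and so they are compatible.
\end{proof}

Let $\cN(Y)$ be the following simplicial complex.
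A vertex is a pair $(\sigma,m)$ of a multicurve $\sigma$ and a choice $m$ of a framing for each piece of $\sigma$.
A finite set of vertices spans a simplex if their multicurves are totally ordered by inclusion, where equal multicurves are allowed.
A simplex is \emph{interior} if one of its multicurves is empty.
The complex is a cone from any vertex $(\emptyset,m)$, so it is contractible.

Let $D_n$ be the rational vector space generated by the oriented interior $n$-simplices of all $\cN(Y)$, modulo isomorphisms of $\G$-surfaces and the usual relation for reversing orientation.
It has the quotient $\ell^1$-norm, and it is the direct sum of subspaces indexed by the isomorphism classes of $Y$.
A generator coming from $Y$ is said to have \emph{level} $\xi(Y)$.

Suppose that all multicurves of an oriented simplex $e$ of $\cN(Y)$ contain $\sigma$, and that $W$ is a piece of $\sigma$.
Replacing each multicurve $\tau$ by $\tau_W$ and restricting the framings, we get an oriented simplex $e_W$ of $\cN(W)$.
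It is regarded as zero if two vertices coincide.
Define $\Psi_Y:C_n(\cN(Y),\mathbb{Q})\longrightarrow D_n$ by
\[
\Psi_Y(e)=\sum_W e_W,
\]
where $W$ runs over the pieces of the smallest multicurve of $e$.
This map is $\Aut(Y)$-invariant, and $\Psi_Y(e)=e$ if $e$ is interior.
We define the boundary of a generator $e$ of $D_n$ to be $\Psi_Y(\partial e)$.
By Lemma \ref{l_piece}, we have $\Psi_Y(e)=\sum_W\Psi_W(e_W)$ when $W$ runs over the pieces of any $\sigma$ contained in all multicurves of $e$.
It follows that
\[
\partial\Psi_Y(e)=\sum_W\Psi_W(\partial e_W)=\Psi_Y(\partial e)
\]
for every simplex $e$.
Hence $D_*$ is a chain complex and each $\Psi_Y$ is a chain map.
Note that different pieces become separate summands.
This allows us to subdivide the base independently for each of them.

The \emph{type} of an interior simplex with ordered vertices is what remains when the covering is forgotten.
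Precisely, it is the homeomorphism class of $Y$ together with the multicurves, the markings underlying the framings, and the record of which curves and which complementary components of these multicurves are $\G$-trivial.
The type of $e$ determines the types of the terms of its boundary.
For a set $\fT$ of types, always assumed to be closed under reordering of vertices, let $D^{\fT}$ be the span of the simplices with types in $\fT$.

\begin{lemma}\label{l_step}
Let $k\geq 1$ and let $\fT$ be a finite set of types, which is empty if $k\geq 2$.
Then there exist a constant $K$ and a finite set $\fT'$ of types of level $k$, which is empty if $k\geq 3$, with the following property.
Any $x\in D_2$ of level at most $k$ with $\partial x\in D^{\fT}$ can be written as
\[
x=x'+y+\partial w,\qquad \|x'\|+\|y\|\leq K\|x\|,
\]
where $x'$ has level at most $k-1$, $y\in D^{\fT'}$ and $w\in D_3$.
\end{lemma}

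\begin{proof}
It suffices to decompose the summand $x_Y$ of $x$ belonging to one $\G$-surface $Y$ with $\xi(Y)=k$.
There are only finitely many possibilities for $Y$ as a topological surface.
For each of them, fix a complex $L$ as in Lemma \ref{l_L}.
If $k=1$, we require $L$ to contain the edges given by the 1-simplices with types in $\fT$.

First we represent $x_Y$ by a surface.
After multiplying by a positive integer, $x_Y$ is a sum of $n=\|x_Y\|$ oriented interior triangles of $\cN(Y)$, each occurring an even number of times.
Since $\partial x\in D^{\fT}$, those interior edges of the triangles whose types are not in $\fT$ cancel in $D_1$.
So they can be paired by elements of $\Aut(Y)$, with opposite orientations.
Here the evenness takes care of edges reversed by an automorphism.
Glue the triangles according to this pairing.
We get a compact oriented surface, with an $\Aut(Y)$-valued holonomy on the complement of the vertices in its interior.
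The holonomy around such a vertex fixes its label $(\sigma,m)$, and so it is trivial if $\sigma=\emptyset$.
If $\sigma\neq\emptyset$, replace the vertex by a boundary circle with one edge, on which the label is constant.

Each component $R$ of the resulting surface has a holonomy $\pi_1(R)\longrightarrow\Aut(Y)$ and an equivariant map $u:\widetilde R\longrightarrow\cN(Y)$.
If $\ell_R$ is the number of its boundary edges, then the sum of $\ell_R+|\chi(R)|+1$ over all $R$ is at most a universal multiple of $n$.
Every boundary edge is either non-interior or of a type in $\fT$.
Send $(\sigma,m)$ to $\sigma$ if $\sigma\neq\emptyset$, and to the marking underlying $m$ otherwise.
This turns $u|_{\partial\widetilde R}$ into an equivariant simplicial map to $L$.
Lemma \ref{l_fill} gives a triangulated $d$-fold covering $R'$ of $R$ and an extension $\overline u:\widetilde R\longrightarrow L$.

Next we lift $\overline u$ to $\cN(Y)$.
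An extra vertex $r$ of $L$ has finite stabilizer, and hence finite valence by cocompactness.
So we can assign to it, $\Mod(Y)$-equivariantly and independently of the covering, a finite set $M(r)$ which contains
\begin{itemize}
\item
a marking of $Y$, and
\item
for each multicurve $\sigma$ adjacent to $r$, a marking of every surface with $\chi<0$ obtained from a component of $Y\setminus\sigma$ by filling in some set of punctures.
\end{itemize}
If $k=1$, the latter surfaces are thrice-punctured spheres.
In this case we put all of their markings in $M(r)$, and also $r$ itself if it is a marking.

For each simplex $t$ of $\widetilde R$, choose a vertex $v(t)=(\sigma,m)$ of $\cN(Y)$ by the following rules.
If the simplex $\overline u(t)$ has multicurves among its vertices, then $\sigma$ is one of them, and otherwise $\sigma=\emptyset$.
If $\overline u(t)$ has extra vertices, then the markings underlying $m$ belong to $M(r)$ for one such vertex $r$.
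The choice can be made equivariant, since $\pi_1(R')$ acts freely on the simplices.
For a boundary vertex $t$, take $v(t)=u(t)$.
For a boundary edge, take the value of $u$ at an endpoint, with $\sigma\neq\emptyset$ if possible.
These choices obey the rules.

If $t_0\subset t_1\subset t_2$, then the non-empty multicurves of the $v(t_i)$ are vertices of $\overline u(t_2)$, and so they are nested.
Hence $v$ defines an equivariant simplicial map $u'$ from the barycentric subdivision of $\widetilde R$ to $\cN(Y)$.
Suppose that the triangle $[v(t_0),v(t_1),v(t_2)]$ is interior.
Then $\overline u(t_0)$ is an extra vertex, so the second rule applies to all three $t_i$.
Since $\overline u(t_2)$ lies in one of finitely many orbits, the type of this triangle lies in a finite set $\fT'$.
If $k\geq 3$, then there are no such triangles.

The maps $u$ and $u'$ agree on $\partial\widetilde R$ up to reparametrization of edges.
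Since $\cN(Y)$ is contractible and $\pi_1(R')$ acts freely on $\widetilde R$, they are equivariantly homotopic relative to the boundary.
So the part of $x_Y$ carried by $R$ differs from $\frac1d\Psi_Y(u'[R'])$ by a boundary.
In the latter chain, the interior triangles contribute to $y$.
Each of the other triangles gives at most $|\chi(Y)|$ generators of level $<k$, which contribute to $x'$.
The norm estimate follows from the count in Lemma \ref{l_fill}.
\end{proof}

\begin{lemma}\label{l_reduce}
There exist a finite set $\fT_0$ of types of level at most $2$ and constants $B_k$ such that any cycle $x\in D_2$ of level at most $k$ is homologous to a cycle $y\in D^{\fT_0}$ with $\|y\|\leq B_k\|x\|$.
\end{lemma}

\begin{proof}
Applying Lemma \ref{l_step} with $\fT=\emptyset$ to the levels $k,k-1,\dots,3$, we replace $x$ by a cycle of level at most $2$.
One more application replaces it by $x_1+y_2$, where $x_1$ has level at most $1$ and the types in $y_2$ belong to a fixed finite set.
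Then the types in $\partial x_1=-\partial y_2$ also belong to a fixed finite set.
So the case $k=1$ of the lemma replaces $x_1$ by $x_0+y_1$, where $x_0$ has level $0$.
Since a thrice-punctured sphere has no curves and finitely many markings, there are finitely many types of triangles of level $0$.
Set $y=x_0+y_1+y_2$.
\end{proof}

\section{Integration along the fiber}\label{s_int}

Let $\Omega$ be the disjoint union of the $\G$-sets $\G/P$, where $P$ runs over the finitely generated abelian subgroups of $\G$.
We will map $D_*$ to $C_{*+2}(\Omega)_\G$ by the method of acyclic carriers.

A group $\La$ is called \emph{admissible} if it is a free product of finitely many infinite cyclic groups and closed orientable surface groups.
Such a group is torsion-free, and each non-trivial element lies in a unique maximal abelian subgroup.
This subgroup is malnormal, and it is either cyclic or conjugate to a torus factor.
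Let $S$ be a non-empty conjugation-invariant set of non-trivial maximal abelian subgroups.

\begin{lemma}\label{l_acyclic}
$H_n(C_*(S)_\La)=0$ for $n\geq 3$.
\end{lemma}

\begin{proof}
By malnormality and torsion-freeness, $\La$ acts freely on the simplices of positive dimension.
So $C_{\geq 1}(S)$ is a free resolution of the kernel $I$ of the augmentation $C_0(S)\longrightarrow\mathbb{R}$, and $H_n(C_*(S)_\La)=H_{n-1}(\La,I)$ for $n\geq 2$.
Thus we have an exact sequence
\[
H_n(\La)\longrightarrow H_n(C_*(S)_\La)\longrightarrow\bigoplus_{P\in S/\La}H_{n-1}(P)\longrightarrow H_{n-1}(\La)
\]
with real coefficients.
The first term vanishes for $n\geq 3$ and the third for $n\geq 4$.
For $n=3$, the last map is injective because the torus factors are independent in $H_2(\La)$.
\end{proof}

Let $V$ be a connected oriented surface of finite type, and $\pi_1(V)\longrightarrow\La$ a homomorphism sending each peripheral loop into a member of $S$.
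Triangulate the closed-up surface with the punctures among the vertices, and label the vertices of $\widetilde V$, including the ideal ones, equivariantly by elements of $S$.
The sum of the triangles represents a class $[V]\in H_2(C_*(S)_\La)$, which is independent of the choices by the prism construction.
It has the following properties.
\begin{enumerate}[(F1)]
\item
Filling in a puncture whose loop dies in $\La$ does not change $[V]$.
\item
If $V$ is cut along disjoint simple loops, each of which maps into a member of $S$, then $[V]$ is the sum of the classes of the components.
\item
If the whole of $\pi_1(V)$ maps into a member of $S$, then $[V]=0$.
\end{enumerate}
Indeed, (F1) is immediate.
For (F2), use a labeling which is constant on each lift of these loops.
For (F3), use a constant labeling.

Suppose now that $\La$ has a non-trivial homomorphism $\rho:\La\longrightarrow\G$.
Let $S(\La)$ be the set of maximal abelian subgroups on which $\rho$ is non-trivial, and set
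\[
A_*(\La)=C_*(S(\La)\times\Omega)_\La.
\]
The second projection gives a map $A_*(\La)\longrightarrow C_*(\Omega)_\G$ of norm at most one.
The first projection $q$ has an equivariant section $j$, because $\rho(P)$ fixes a point of $\Omega$ for any $P\in S(\La)$.
So $A_*(\La)$ has the same homology as $C_*(S(\La))_\La$.

Consider a homomorphism $\phi:\La\longrightarrow\La'$ and $\gamma\in\G$ with $\rho'\circ\phi=\gamma\rho\gamma^{-1}$.
Sending $(P,\omega)$ to $(P',\gamma\omega)$, where $P'$ is the maximal abelian subgroup containing $\phi(P)$, we obtain a chain map $A_*(\La)\longrightarrow A_*(\La')$ which commutes with the maps to $C_*(\Omega)_\G$.
If $\phi$ is the conjugation by $\lambda\in\La$ and $\gamma=\rho(\lambda)$, then this chain map is the identity.
Hence, when our groups are quotients of fundamental groups, a map of spaces with $\G$-coverings induces a chain map which is independent of base points.

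For an interior simplex $e$ of $\cN(Y)$, let $\La_e$ be the quotient of $\pi_1(Y)$ obtained by killing, for every multicurve $\sigma$ of $e$, the $\G$-trivial curves of $\sigma$ and the fundamental groups of the $\G$-trivial components of $Y\setminus\sigma$.
The monodromy of the covering factors through $\La_e$.
This group is admissible.
In fact, pinching the $\G$-trivial curves gives a nodal surface, whose fundamental group is the free product of those of its normalized components and of its dual graph.
The $\G$-trivial components correspond to connected subgraphs, any two of which are nested or disjoint.
Killing them deletes the factors at their vertices and collapses the maximal subgraphs.

Each term $e'$ of the boundary of $e$ in $D_*$ lives on $Y$ or on a piece, and the inclusion induces $\La_{e'}\longrightarrow\La_e$.
By Lemma \ref{l_piece}, the induced maps $A_*(\La_{e'})\longrightarrow A_*(\La_e)$ are compatible with taking faces twice.
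We omit them from the notation.

\begin{lemma}\label{l_Phi}
One can assign to each oriented interior $n$-simplex $e$ with $n\leq 3$ a chain $\varphi(e)\in A_{n+2}(\La_e)$, invariant under isomorphisms and alternating in the vertices, so that the following {\rm (i)--(iii)} hold.
\begin{enumerate}[\rm (i)]
\item
If $n=0$, then $\varphi(e)$ is a cycle representing $[Y]$.
\item
If $n\geq 1$, then $\partial\varphi(e)=\sum\pm\varphi(e')$, where $\sum\pm e'$ is the boundary of $e$ written out term by term.
\item
If $n\leq 2$ and $e$ has level at most $2$, then $\|\varphi(e)\|$ is bounded by a constant depending only on the type of $e$.
\end{enumerate}
In particular, $\varphi$ induces linear maps $\Phi:D_n\longrightarrow C_{n+2}(\Omega)_\G$ for $n\leq 3$ which commute with the boundary.
\end{lemma}

\begin{proof}
We first show that (i) and (ii) can be solved by induction on $n$, whatever choices were made before.
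The right-hand side $z$ of (ii) is a cycle of degree $n+1$ in $A_*(\La_e)$.
If $n\geq 2$, then it is a boundary by Lemma \ref{l_acyclic}.
If $n=1$ and the multicurves of $e$ are $\emptyset$ and $\sigma$, then $z$ represents $\pm([Y]-\sum[W])$, where $W$ runs over the pieces of $\sigma$.
A filled component of $Y\setminus\sigma$ which is not a piece either is killed in $\La_e$, or has abelian fundamental group with non-trivial monodromy.
So $z$ is a boundary by (F1)--(F3).
A simplex with ordered vertices has no non-trivial automorphism, since one vertex is a framing of $Y$.
Choose a solution for each isomorphism class of ordered simplices, and take the signed average over the orderings.

To obtain (iii), we make these choices carefully on simplices of level at most $2$, which form a subcomplex.
The group $\La_e$ depends only on the type $\ft$ of $e$, and we write it as $\La_\ft$.
Let $S_\ft$ be the set of maximal abelian subgroups of $\La_\ft$ whose monodromy is non-trivial for every simplex of type $\ft$, over every group $\G$.
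The face maps send $S_{\ft'}$ into $S_\ft$.
Moreover $S_\ft$ contains all the subgroups used above for (F1)--(F3), because $\G$-triviality of curves and components is recorded in $\ft$.
It is non-empty, because a surface with $\chi<0$ and $\xi\leq 2$ has a puncture.
So the same induction, carried out on types, gives chains
\[
\varphi_0(\ft)\in C_{n+2}(S_\ft)_{\La_\ft}
\]
which satisfy (i) and (ii) and do not involve $\G$.

Now we construct $\varphi(e)$ in $C_*(S_\ft\times\Omega)_{\La_e}\subset A_*(\La_e)$ so that $q\varphi(e)=\varphi_0(\ft)$.
For $n=0$, set $\varphi(e)=j\varphi_0(\ft)$.
For $n\geq 1$, the cycle $z$ satisfies $qz=\partial\varphi_0(\ft)$ by induction.
Let $\Pi$ be the prism operator with $\partial\Pi+\Pi\partial=\mathrm{id}-jq$.
Each prism simplex has two vertices with the same first coordinate, so $q\Pi=0$.
Thus
\[
\varphi(e)=j\varphi_0(\ft)+\Pi z
\]
satisfies $\partial\varphi(e)=z$, $q\varphi(e)=\varphi_0(\ft)$ and $\|\varphi(e)\|\leq\|\varphi_0(\ft)\|+(n+2)\|z\|$.
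The signed average preserves these properties, and (iii) follows by induction.
\end{proof}

\section{Proofs of Theorem \ref{thm_A} and Corollaries \ref{cor_B} and \ref{cor_C}}

\begin{proof}[Proof of Theorem \ref{thm_A}]
We may assume that $g\geq 2$.
Set $\G=\pi_1(X)$, and equip every space mapping to $X$ with the pull-back of $\widetilde X$.
We use the notation of Subsection \ref{ss_stable}.

\medskip
\noindent\emph{Step 1.}
First we associate a cycle in $D_2$ with $f$.
For a vertex $b$ of $\cT$, let $\cY(b)$ be the set of components of $\overline F_b$ which are $\G$-surfaces.
It has at most $g$ elements, each with $\xi\leq 3g-3$.
Fix a framing for each of them.

Let $t=(b_0,\dots,b_n)$ be a simplex of $\cT$ and $Y\in\cY(b_0)$.
Set $\sigma_0=\emptyset$, and let $\sigma_i$ be the multicurve determined by $Y\cap\partial V(b_0,b_i)$ for $i\geq 1$.
All components of $V(b_0,b_i)$ are $\G$-trivial, since they lie in balls.
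So, by Lemma \ref{l_piece}, the pieces of $\sigma_i$, taken over all $Y\in\cY(b_0)$, are exactly the members of $\cY(b_i)$.
With the fixed framings, $\sigma_i$ defines a vertex $v_i$ of $\cN(Y)$.
If $n=2$, then $\sigma_1\cup\sigma_2$ is a multicurve with the same pieces as $\sigma_2$, and it defines a vertex $v_{12}$.
Set
\begin{gather*}
\theta(b_0)=\sum_Y\Psi_Y[v_0],\qquad \theta(b_0,b_1)=\sum_Y\Psi_Y[v_0,v_1],\\
\theta(b_0,b_1,b_2)=\sum_Y\Psi_Y\bigl([v_0,v_1,v_{12}]-[v_0,v_2,v_{12}]\bigr).
\end{gather*}
We have $\Psi_Y[v_2,v_{12}]=0$, because the two vertices coincide on each piece.
We also have $\sum_Y\Psi_Y[v_1,v_{12}]=\theta(b_1,b_2)$.
It follows that $\theta:C_*(\cT,\mathbb{Q})\longrightarrow D_*$ is a chain map.
By \eqref{eqn_T}, the image $x$ of the fundamental cycle of $B$ satisfies
\begin{equation}\label{eqn_x}
\|x\|\leq 2gc_0\bigl(s(f)+|\chi(B)|+1\bigr).
\end{equation}

\medskip
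\noindent\emph{Step 2.}
Next we show that $\Phi(x)$ represents $[X]_\Omega$.
For $t=(b_0,\dots,b_n)$ and a component $Q$ of $X_t$, let $\La_Q$ be the quotient of $\pi_1(Q)$ obtained by killing the fundamental groups of all $\G$-trivial components of $\overline F_{b_0},\dots,\overline F_{b_n}$ which map into $Q$.
The space $Q$ retracts onto a point or a nodal surface in $F_{b_n}$.
Apart from spheres contained in the balls, the killed components correspond to nested or disjoint connected subgraphs of the dual graph.
So $\La_Q$ is admissible, for the same reason as $\La_e$.

Let $E_Q$ be the vertex set of the covering of $Q$ with group $\La_Q$, and set
\[
A_*(t)=\bigoplus_Q C_*\bigl((S(\La_Q)\times\Omega)\sqcup E_Q\bigr)_{\La_Q}.
\]
If $Q$ is not $\G$-trivial, then its summand has the homology of $C_*(S(\La_Q))_{\La_Q}$ by Subsection \ref{ss_amen}.
If $Q$ is $\G$-trivial, then $S(\La_Q)$ is empty, $\La_Q$ is free and the summand computes $H_*(\La_Q)$.
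Hence, by Lemma \ref{l_acyclic},
\begin{equation}\label{eqn_At}
H_i(A_*(t))=0\qquad (i\geq 3).
\end{equation}
An inclusion $t'\subset t$ induces a chain map $A_*(t')\longrightarrow A_*(t)$.
Moreover a fixed equivariant map from the vertices of $\widetilde X$ to $\Omega$ gives compatible maps $A_*(t)\longrightarrow C_*(\Omega)_\G$.

We have two chains in $A_{n+2}(t)$.
The first is the sum $\psi(t)$ of the $(n+2)$-simplices of $X_t$, oriented by the orientation of $t$ followed by that of the fiber.
The critical points in $X_t$ form a set of dimension at most $n$, so $\partial\psi(t)=\psi(\partial t)$.
The sum of the $\psi(t)$ over the fundamental cycle of $B$ is the fundamental cycle of $X$.

The second is the signed sum $\psi'(t)$ of the chains $\varphi(e)$ over the terms $e$ of $\theta(t)$.
To regard it as an element of $A_*(t)$, we check that $\pi_1(Y)\longrightarrow\La_Q$ factors through $\La_e$.
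The curves of $e$, and the components of $V(b_0,b_i)$, are null-homotopic in $Q$.
Any other $\G$-trivial complementary component of a multicurve of $e$ comes from a $\G$-trivial component of some $\overline F_{b_i}$, so it is also killed in $\La_Q$.
By Lemma \ref{l_Phi}\,(ii) and the computation in Step 1, $\partial\psi'(t)=\psi'(\partial t)$.

For a vertex $b$, the cycle $\psi(b)$ represents the sum of the classes of all components of $\overline F_b$, and $\psi'(b)$ represents the sum over $\cY(b)$.
A component outside $\cY(b)$ is $\G$-trivial or a torus.
Its class is zero by (F3), or because $H_2$ of a free group vanishes.
So $\psi(b)$ and $\psi'(b)$ are homologous.
By \eqref{eqn_At}, we can now choose inductively $\eta(t)\in A_{n+3}(t)$ with
\[
\partial\eta(t)=\psi(t)-\psi'(t)-\eta(\partial t).
\]
Map this equality to $C_*(\Omega)_\G$ and sum it over the fundamental cycle of $B$.
It shows that $\Phi(x)$ represents $[X]_\Omega$.

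\medskip
\noindent\emph{Step 3.}
By Lemma \ref{l_reduce}, $x$ is homologous to $y\in D^{\fT_0}$ with $\|y\|\leq B_{3g-3}\|x\|$.
Then $\Phi(y)$ also represents $[X]_\Omega$.
Since $\fT_0$ is finite, Lemma \ref{l_Phi}\,(iii) gives $\|\Phi(y)\|\leq c_1\|y\|$ with a universal constant $c_1$.
By Lemma \ref{l_amen} and \eqref{eqn_x},
\begin{equation}\label{eqn_plus}
\|X\|\leq C_g'\bigl(s(f)+|\chi(B)|+1\bigr),\qquad C_g'=2gc_0c_1B_{3g-3}.
\end{equation}
This proves \eqref{eqn_A} with $C_g=2C_g'$, unless $s(f)=\chi(B)=0$.
In that case $f$ is a bundle over a torus.
Lifting $f$ to a finite covering of $B$, we may assume that the fibers are connected.
Apply \eqref{eqn_plus} to the pull-back over a connected $d$-fold covering of the torus.
Then $d\|X\|\leq C_g'$ for all $d$, and hence $\|X\|=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_B}]
In (i), the projection has no critical points and $|\chi(B)|\leq\chi(X)$.
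So Theorem \ref{thm_A} gives the upper bound.
The lower bound is that of \cite{bu2}.

In (ii), we may assume that the critical values are distinct.
A local perturbation replaces each Lefschetz critical point by a critical circle with three cusps and embedded image, and it raises the genus of the fibers inside this image by one \cite{le}.
We obtain a stable map of genus at most $g+1$ with $s(f)=4n$.

In (iii), the trisection is given by a stable map of genus $g$ to a disk in $S^2$.
Its critical image is embedded and consists of one definite fold circle and $g$ further circles, each with at most three cusps \cite{bs}.
So $s(f)\leq 4g+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_C}]
Let $z$ be an integral singular 2-cycle in $Z$.
Gluing its triangles, we obtain maps from closed connected oriented surfaces $R_i$ to $Z$ which together represent $[z]$ and satisfy $\sum|\chi(R_i)|\leq\|z\|$.
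Let $X_i\longrightarrow R_i$ be the pulled-back bundles.
By Theorem \ref{thm_A},
\[
|\langle p_!\alpha,z\rangle|\leq\sum_i|\langle\alpha,[X_i]\rangle|\leq\|\alpha\|_\infty\sum_i\|X_i\|\leq C_g\|\alpha\|_\infty\|z\|.
\]
By homogeneity and approximation, this holds for all real cycles.
By the Hahn--Banach theorem, the functional $\langle p_!\alpha,\cdot\,\rangle$ on cycles extends to a cochain of norm at most $C_g\|\alpha\|_\infty$.
This cochain vanishes on boundaries and represents $p_!\alpha$.

For the second assertion, let $M\longrightarrow S^1$ be a hyperbolic mapping torus with fiber $\Sigma_g$.
Let $N$ be a point if $n=3$, and a closed oriented hyperbolic $(n-3)$-manifold if $n\geq 5$.
The product $\alpha\in H^n(M\times N,\mathbb{R})$ of the volume classes is bounded.
Its integral along the fiber is a non-zero class of top degree on $S^1\times N$.
Since $\|S^1\times N\|=0$, this class is not bounded.
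\end{proof}

\end{document}
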